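# Irreducibility of constant-term polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Phi,\Psi$ be Laurent polynomials in any number of variables with coefficients in $K[x]$, where $K$ is a number field, and let $u_n(x)$ be the constant term of $\Phi^n\Psi$. We prove that, whenever $u_n\ne0$, all but boundedly many of its roots have degree at least $cn$. Thus the number of distinct irreducible factors of $u_n$ is bounded. For a class of nondegenerate pencils $f+xg$ containing the Legendre case, we prove the exact analogue of Stieltjes' irreducibility conjecture in all large degrees. We do the same for every family $\sum_k\binom nk^r\binom{n+k}k^sx^k$ with $r\ge1$ and $r+s\ge2$, including the Apéry and Franel polynomials. Roots of bounded height are treated by interpolation in the index $n$ and congruences modulo primes comparable to $n$. Roots of large height are treated by Padé approximation in $x$.

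**Keywords:** irreducibility; constant terms; Legendre polynomials; Apéry polynomials; heights.

**Mathematics Subject Classification (2020):** Primary 11R09; Secondary 11G50, 11B37, 33C20.

## 1. Introduction

Let $\operatorname{CT}$ denote the constant term in $t=(t_1,\dots,t_m)$. For a number field $K$ and $\Phi,\Psi\in K[x][t^{\pm1}]$, put
$$u_n(x)=\operatorname{CT}(\Phi^n\Psi),\qquad w_n(x)=\operatorname{CT}(\Phi^n). \tag{1.1}$$
The Legendre polynomials $P_n$ have this form. So do the Jacobi polynomials with nonnegative integer parameters, and the sums
$$\mathcal A_n^{r,s}(x)=\sum_{k=0}^n\binom nk^r\binom{n+k}k^sx^k\qquad(r\ge1,\ s\ge0).$$
Stieltjes conjectured in 1890 that $P_n$ is irreducible apart from a possible factor $x$, and Deng [9] recently proved this. Our first theorem shows that boundedness of the number of factors holds for every family (1.1).

**Theorem 1.1 (Bounded number of factors).** *There is a constant $C=C(K,\Phi,\Psi)$ such that, whenever $u_n\neq0$, all but at most $C$ of the distinct roots of $u_n$ have degree at least $n/C$ over $K$. Consequently, the number of distinct irreducible factors of $u_n$ in $K[x]$ is bounded independently of $n$.*

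The corresponding statement for general holonomic families is false, as $x^n-1$ shows.

A Laurent polynomial $f$ is *nondegenerate* if, for each face $\Gamma$ of its Newton polytope, including the polytope itself, the part $f_\Gamma$ supported on $\Gamma$ and its partial derivatives have no common zero in $(\overline{\mathbb Q}^\times)^m$.

**Theorem 1.2 (Stieltjes' conjecture for pencils).** *Let $f,g\in K[t^{\pm1}]$, with $f$ nondegenerate and $\operatorname{CT}f=0$. Suppose that the Newton polytope of $g$ lies in that of $f$ and has the origin as a vertex. Then, for all large $n$, the polynomial $\operatorname{CT}((f+xg)^n)$ is a power of $x$ times an irreducible polynomial of $K[x]$.*

One may take $g=1$ whenever the polytope of $f$ contains the origin. The choice $f=t-t^{-1}$, $g=1+t$ gives $(x+2)^nP_n(x/(x+2))$.

**Theorem 1.3 (Apéry and Franel polynomials).** *Fix $r\ge1$ and $s\ge0$ with $r+s\ge2$, and let $n$ be large. If $n$ is odd and either $s=0$ or $r=s=1$, then $\mathcal A_n^{r,s}(x)/(1+2^sx)$ is irreducible in $\mathbb Q[x]$. In all other cases $\mathcal A_n^{r,s}(x)$ is irreducible in $\mathbb Q[x]$.*

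Wahab [20] treated Legendre polynomials of special degrees by Newton polygons. Deng settled all degrees by estimating the resultant of two hypothetical factors. Nguyen-Dang [16] extended that comparison to several Jacobi families and determined their Galois groups. Kadets and Mangoubi [11] showed independently that a nonzero number is a root of only finitely many $P_n$. The resultant method relies on orthogonality and a differential equation of order two. Our families satisfy equations of arbitrary order and need not have real roots. We do not obtain explicit thresholds for $n$, and we do not determine Galois groups.

From [9] we keep the idea of weighing an archimedean estimate against the primes comparable to $n$. Lemma 2.1 is a standard Lucas-type congruence; compare [6]. The use of congruences in Section 3 is in the spirit of Perelli and Zannier [17]. Section 4 adapts Thue's method as used by Amoroso, Masser and Zannier [1] for power sums. In both sections, derived approximants are bounded by a device of D. and G. Chudnovsky [7].

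### 1.1 Preliminary theorems

Absolute values on a number field $E$ extend the usual ones on $\mathbb Q$. Sums over places carry the weights $[E_v:\mathbb Q_v]/[E:\mathbb Q]$. We write $h$ for the absolute logarithmic height. For vectors and polynomials it is the projective height of the coefficients.

We use standard height inequalities freely [5, Chapter 1]. In particular, a root $\xi$ of multiplicity $\mu$ of a polynomial $F\ne0$ satisfies
$$\mu\,h(\xi)\le h(F)+\log(\deg F+1). \tag{1.2}$$

**Theorem 1.4 (Differential equations).** *Let $U=\sum_n u_nT^n$.*

1. *The partial derivatives of $U$ span a finite-dimensional space over $K(T,x)$.*
2. *After any embedding $K(x)\subset\mathbb C$, the series $U$ is annihilated by a nonzero linear differential operator over $\mathbb C(T)$ with regular singularities and rational exponents.*

The first assertion is Lipshitz's theorem on diagonals [14]. The second is the regularity and monodromy theorem for Gauss–Manin connections [8; 12, §14], since $U$ is a period of the form $\Psi(1-T\Phi)^{-1}\prod dt_i/t_i$.

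**Theorem 1.5 (Bézivin, Methfessel [4, 15]; see also [3, Corollary 1.5]).** *If a complex sequence satisfies a nonzero linear recurrence with polynomial coefficients, its zero set is the union of finitely many arithmetic progressions and a set of density zero.*

**Theorem 1.6 (Duistermaat–van der Kallen [10]).** *If all positive powers of a complex Laurent polynomial have constant term zero, its Newton polytope does not contain the origin.*

**Theorem 1.7 (Absolute Siegel lemma; Roy–Thunder [19]).** *A system of at most $N/2$ homogeneous linear equations in $N$ unknowns over $\overline{\mathbb Q}$, each of height at most $\eta$, has a nonzero solution of height at most $\eta+O(N)$. The implied constant is absolute.*

**Theorem 1.8 (Nondegeneracy; see [2, §4]).** *Let $f\in K[t^{\pm1}]$ be nondegenerate with Newton polytope $\Delta$, and let $S_i$ be the space of Laurent polynomials supported in $i\Delta$. For large $i$,*
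$$S_{i+1}=S_if+\sum_jS_i\,t_j\frac{\partial f}{\partial t_j}.$$

### 1.2 Outline of the proof

Suppose that $u_n(\xi)=0$, where $\xi$ has bounded height and degree small compared with $n$. If $n=ap+k$, with $k$ small compared with the prime $p$, then
$$w_a(\xi)^p\,u_k(\xi)\equiv0\pmod p.$$
Small degree limits the ramification of $\xi$. For bounded $a$, this forces $p\mid u_k(\xi)$ at almost all of these primes.

Take $I\approx n/\lambda$, where $\lambda$ is a large constant, and let $J$ be a fixed multiple of $I$. The primes with $I\le k\le J$ have product about $\lambda^{J-I}$. Section 3 constructs a polynomial of degree at most $J-2I$ whose value at each such $k$ is a multiple of $u_k(\xi)$. Its value at $n$ is nonzero and divisible by almost all these primes, but has size at most $\exp(O(I))\lambda^{J-2I}$. This is a contradiction.

Section 4 shows that only boundedly many roots have large height, which gives Theorem 1.1. For pencils, Section 5 excludes those roots altogether and finds an irreducible factor of degree $n-o(n)$. Section 6 combines these results.

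## 2. Reduction and construction of the recurrence

This section prepares the congruence, the recurrence and the linear algebra used later. Multiplying $\Phi$ and $\Psi$ by nonzero integers does not change the roots of $u_n$, so we may take their coefficients integral when convenient.

### 2.1 The congruence and the recurrence

**Lemma 2.1.** *There is $\kappa\geq1$ such that, for all $a,k\ge0$ and all primes $p>\kappa(k+1)$,*
$$u_{ap+k}(x)\equiv w_a(x)^p\,u_k(x)\pmod p.$$

*Proof.* Choose $\kappa$ larger than the denominators of the coefficients and the absolute values of the exponents in $\Phi,\Psi$. If $\Phi^a=\sum_\nu c_\nu t^\nu$, then $\Phi^{ap}\equiv\sum_\nu c_\nu^pt^{p\nu}$. All exponents in $\Phi^k\Psi$ have absolute value less than $p$. Hence only $\nu=0$ contributes to the constant term of the product. ∎

**Lemma 2.2.** *Either $u_n=0$ for all large $n$, or there is $M\geq1$ such that $\{a:w_{Ma}=0\}$ has density zero.*

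*Proof.* Embed $K(x)$ in $\mathbb C$ and apply Theorems 1.4 and 1.5 to $w$. Let $M$ be a common multiple of the moduli of the infinite progressions. If none of them meets $M\mathbb Z$, we are done. Otherwise $w_n=0$ for all large multiples $n$ of $M$. By Theorem 1.6, applied to a power of $\Phi$, the polytope of $\Phi$ avoids the origin. Then $u_n=0$ for large $n$. ∎

**Lemma 2.3.** *Suppose that $u_n\ne0$ for infinitely many $n$. After replacing $\Psi$ by a suitable $\Phi^{k_0}\Psi$, we have $u_0\ne0$ and*
$$\beta(k)Y_{k+1}=A(k)Y_k\quad(k\ge0),\qquad Y_k=(u_k,\dots,u_{k+e-1})^{\mathsf T}. \tag{2.1}$$
*Here $\beta\in\mathbb Q[z]$ is monic of some degree $\delta$, and $A\in M_e(K(x)[z])$ has entries of degree at most $\delta$. Moreover $\det A\neq0$, and all roots of $\beta$ and $\det A$ are negative rational numbers.*

*Proof.* The minimal operator annihilating $U$ is defined over $K(x)$. It is a right factor of the operator in Theorem 1.4(2), so it has regular singularities and rational exponents. Write it as $\sum_{l=0}^eT^la_l(T\partial_T)$ with $a_0a_e\ne0$, and let $\delta$ be its order. Up to a change of sign in the variable, $a_0$ and $a_e$ are the indicial polynomials at $0$ and $\infty$. They therefore have degree $\delta$ and rational roots.

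Comparing coefficients gives $\sum_la_l(k+e-l)u_{k+e-l}=0$, and $e\ge1$ because $u$ is not eventually zero. The companion form of this recurrence is (2.1), with $\beta(z)$ proportional to $a_0(z+e)$ and $\det A$ proportional to $\beta^{e-1}a_e$. A suitable large shift makes all their roots negative and $u_0\ne0$. ∎

### 2.2 Subspaces over a rational function field

Let $W\subset\overline{\mathbb Q}(z)^e$ be a subspace of dimension $d$. Its *Plücker vector* is a generator $y$ of $\bigwedge^dW$ whose coordinates are coprime polynomials. We write $\deg W$ for the largest degree of these coordinates. The annihilator of $W$ has the same degree. Both spaces are spanned by polynomial vectors of degree at most $\deg W$.

The *fibre* $W(\alpha)$ consists of the values at $\alpha$ of the elements of $W$ that are regular there. It has dimension $d$ and Plücker vector $y(\alpha)$. A vector $v$ lies in $W$ exactly when $v\wedge y=0$. A row vector $\ell$ annihilates $W(\alpha)$ exactly when the contraction $\iota_\ell y(\alpha)$ vanishes. Throughout, $\pi=(1,0,\dots,0)$.

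## 3. A lower bound for the degree of a root of bounded height

We now treat roots of height at most a given number $H\geq0$.

**Theorem 3.1 (Degree bound).** *Suppose that $u_n\ne0$ for infinitely many $n$ and that $\{a:w_a=0\}$ has density zero. For every $H$ there are $c>0$ and a finite set $\Sigma\subset\overline{\mathbb Q}$ such that*
$$u_n(\xi)=0,\quad h(\xi)\le H,\quad\xi\notin\Sigma\qquad\Longrightarrow\qquad[K(\xi):K]\ge cn.$$

It suffices to consider large $n$, and we may assume (2.1). We place in $\Sigma$ the poles of the coefficients of $A$, the zeros of the leading coefficient of $\det A$, and the zeros of $u_0$.

Fix $\xi\notin\Sigma$ with $h(\xi)\le H$, and specialize $x=\xi$ in $A$ and $Y_k$. Then $A(k)$ is invertible and $Y_k\ne0$ for every $k\ge0$. In this section, "bounded" and $O(\cdot)$ refer to constants depending only on $K,\Phi,\Psi,H$.

### 3.1 Stable subspaces

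Call $W\subset\overline{\mathbb Q}(z)^e$ *stable* if it is preserved by $v(z)\mapsto A(z-1)v(z-1)$. In that case $A(k)W(k)=W(k+1)$ for $k\ge0$.

**Lemma 3.2.** *If $W$ is stable and $Y_k\in W(k)$ for all $k\ge0$, then $\pi W(n)\ne0$ for every $n$ beyond a bounded threshold.*

*Proof.* We first bound $\deg W$, by the reasoning behind Petkovšek's algorithm [18]. The Plücker vector satisfies
$$\Bigl(\bigwedge\nolimits^dA(z)\Bigr)y(z)=\varrho(z)\,y(z+1).$$
Coprimality shows that $\varrho$ is a polynomial, and multiplication by the adjugate shows that it divides a power of $\det A$. Thus $\varrho=\mu\varrho_0$, where $\mu\neq0$ is a scalar and $\varrho_0$ belongs to a fixed finite subset of $\mathbb Q[z]$.

Let $y_0$ be a nonzero coordinate of $y$. For $0\le l\le\binom ed$, iteration expresses $\mu^ly_0(z+l)$ as a linear form in $y(z)$. Its coefficients are rational functions of bounded degree and height. These forms are linearly dependent, so Cramer's rule gives
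$$\sum_lf_l(z)\mu^ly_0(z+l)=0,$$
where $(f_l)$ is a nonzero polynomial vector of bounded degree and height. The terms of highest degree show that $\mu$ is a root of a nonzero polynomial of bounded degree and height. Hence $h(\mu)$ is bounded.

Rewrite the relation as $\sum_lg_l\,\Delta^ly_0=0$, where $\Delta$ is the forward difference. Put $D_0=\deg y_0$. The terms of highest degree now give
$$\sum\operatorname{lc}(g_l)\,D_0(D_0-1)\cdots(D_0-l+1)=0,$$
where the sum runs over those $l$ that maximize $\deg g_l-l$. So $D_0$ is a root of a nonzero polynomial of bounded degree and height. Therefore $\deg W\le D_1$ for a constant $D_1$.

Let $\mathcal R$ be the space of polynomial rows $\ell$ of degree at most $D_1$ with $\ell(k)Y_k=0$ for all $k\geq0$. It contains a spanning set of the annihilator of $W$. Its defining equations are specializations of linear forms over the Noetherian ring $K[x]$. A fixed finite set of them therefore suffices for every $\xi$, so $\mathcal R$ has a basis of bounded height.

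From this basis choose a maximal subset $\ell_1,\dots,\ell_j$ independent over $\overline{\mathbb Q}(z)$. The row $\pi$ is independent of these, since $u_k(\xi)\ne0$ infinitely often. Let $\chi(z)$ be a nonzero maximal minor of the matrix with rows $\pi,\ell_1,\dots,\ell_j$. Its cofactors give a polynomial vector $v$ with $\ell_iv=0$ for all $i$ and $\pi v=\chi$. Then $v\in W$. Since $\chi$ has bounded degree and height, its integer roots are bounded. ∎

### 3.2 The auxiliary polynomials

Let $\lambda$ be a large parameter, on which implied constants will not depend. Let $n$ be large in terms of $\lambda$, and put
$$I=\lfloor n/\lambda\rfloor,\qquad L=(\delta+2)I,\qquad J=2eL,\qquad D=J-2I.$$
We seek $\mathbf c=(c_0,\dots,c_J)\ne0$ and a polynomial vector $N_0$ of degree at most $J-L$ such that
$$N_0(k)=c_kY_k\qquad(0\le k\le J).$$
The vanishing of the differences of order $J-L+1$ imposes $eL$ linear equations of height $O(I)$. Theorem 1.7 gives a solution with $h(\mathbf c)=O(I)$. Since $Y_k\ne0$, we have $N_0\ne0$.

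For $0\le i\le I$ define
$$N_i(z)=i!^{-\delta}A(z-1)\cdots A(z-i)\,N_0(z-i).$$
Then $\deg N_i\le D$. By (2.1), for $I\le k\le J$,
$$N_i(k)=c_{k-i}\,\gamma_i(k)\,Y_k,\qquad\gamma_i(k)=\prod_{\rho}\binom{k-1-\rho}{i}, \tag{3.1}$$
where $\rho$ runs over the roots of $\beta$ with multiplicity. Working in a number field containing all the data, put
$$\Gamma_v=\|\mathbf c\|_v\max_{0\le i\le I\le k\le J}\max\{1,\|\gamma_i(k)Y_k\|_v\}.$$

**Lemma 3.3.** *We have $\sum_v\log\Gamma_v=O(I)$. For $0\le i\le I$:*

1. *If $v$ is finite, then $\|N_i(k)\|_v\le\Gamma_v$ for all $k\in\mathbb Z$.*
2. *If $v$ lies above a prime $p>J$, every coefficient of $N_i$ has absolute value at most $\Gamma_v$.*
3. *If $v$ is infinite, $R\ge J$ and $|z|\le R$, then $\|N_i(z)\|_v\le\Gamma_v\exp(4J)(R/J)^D$.*

*Proof.* If $q$ is a common denominator of the roots of $\beta$, the numbers $q^{2\delta I}\gamma_i(k)$ are integers of size $\exp(O(I))$. The polynomials $u_k$ involved have degree $O(I)$ and integral coefficients whose conjugates have size $\exp(O(I))$. This proves the first assertion.

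Statements (1) and (2) follow from Newton's formula
$$N_i(z)=\sum_{j\le D}\Delta^jN_i(I)\binom{z-I}j.$$
At an infinite place, the $j$th term has norm at most
$$\Gamma_v\frac{(4R)^j}{j!}\le\Gamma_v\Bigl(\frac RJ\Bigr)^D\frac{(4J)^j}{j!}.$$
Summation gives (3). ∎

**Lemma 3.4.** *If $\lambda$ is large enough, then $\pi N_i(n)\ne0$ for some $i\le I$.*

*Proof.* Let $d\le e$ be maximal such that $N_0,\dots,N_{d-1}$ are independent over $\overline{\mathbb Q}(z)$. Their span $W$ is stable. Some $c_k$ is nonzero, so $Y_k\in W(k)$ for that $k$, and hence for all $k\ge0$.

Let $\omega$ be a nonzero maximal minor of $(N_0,\dots,N_{d-1})$. Write $D'\le eJ$ for its degree and $\omega_0$ for its leading coefficient. Suppose that $\omega(n-i)=0$ for all $0\le i\le I-e$.

At finite places, $D'!\,\omega_0=\Delta^{D'}\omega(0)$ has absolute value at most $\Gamma_v^d$. At infinite places, Jensen's formula gives
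$$|\omega_0|_v\,J^{D'}\Bigl(\frac n{2J}\Bigr)^{I-e}\le\max_{|z|=J}|\omega(z)|_v\le\Gamma_v^d\exp(O(I)).$$
Since $D'!\le(eJ)^{D'}$, the product formula yields $(I-e)\log(n/2J)\le O(I)$. This is false for large $\lambda$, because $n/J$ is at least a fixed multiple of $\lambda$.

So for some $i\le I-e$, the vectors $N_0(n-i),\dots,N_{d-1}(n-i)$ span $W(n-i)$. Applying $A(n-1)\cdots A(n-i)$ shows that $N_i(n),\dots,N_{i+d-1}(n)$ span $W(n)$. Now use Lemma 3.2. ∎

### 3.3 The product formula

**Proof of Theorem 3.1.** Let $\mathcal P$ be the set of primes $p$ for which
$$n=ap+k,\qquad I\le k\le J,\qquad1\le a\le\lambda/C_1,\qquad w_a\ne0.$$
The constant $C_1$, independent of $\lambda$, is chosen so that these conditions force $p>\kappa(J+1)$. In particular, $p$ determines $a$ and $k$.

By the prime number theorem, each $a$ contributes $(1+o(1))(J-I)/a$ to $\sum_{p\in\mathcal P}\log p$ as $n\to\infty$. By the density hypothesis, the sum of $1/a$ over the permitted values is asymptotic to $\log\lambda$ as $\lambda\to\infty$. Since $J/I$ is fixed, for large $\lambda$ and then large $n$ we obtain
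$$\sum_{p\in\mathcal P}\log p\ge\bigl(J-\tfrac32I\bigr)\log\lambda. \tag{3.2}$$

Add to $\Sigma$ the roots of the nonzero $w_a$ with $a\le\lambda$. Suppose that $u_n(\xi)=0$ and $[K(\xi):K]<cn$. Call a place $v$ above $p\in\mathcal P$ *bad* if $|\xi|_v>1$ or $|w_a(\xi)|_v<1$. Ramification indices in $K(\xi)$ are at most $[K(\xi):\mathbb Q]$, so at a bad place
$$\log p\le[K(\xi):\mathbb Q]\bigl(\log^+|\xi|_v+\log^+|w_a(\xi)|_v^{-1}\bigr).$$
Therefore
$$\sum_{v\text{ bad}}\log p\le[K(\xi):\mathbb Q]\Bigl(h(\xi)+\sum_ah(w_a(\xi))\Bigr)\le I, \tag{3.3}$$
provided that $c$ is small in terms of $\lambda$ and the fixed data.

At every other place above $p\in\mathcal P$, Lemma 2.1 gives $|u_k(\xi)|_v\le1/p$. By (3.1), $|\pi N_i(k)|_v\le\Gamma_v/p$. Since $n\equiv k\pmod p$, Lemma 3.3(2) gives
$$|\pi N_i(n)|_v\le\Gamma_v/p.$$

Choose $i$ as in Lemma 3.4 and apply the product formula to $\pi N_i(n)$. At the remaining places use Lemma 3.3, with $R=n\le\lambda J$. By (3.2) and (3.3),
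$$0\le O(I)+D\log\lambda-\bigl(J-\tfrac32I\bigr)\log\lambda=O(I)-\tfrac12I\log\lambda.$$
This is impossible when $\lambda$ is large enough. ∎

The following consequence will be our tool for excluding fixed roots.

**Corollary 3.5.** *Let $\Phi,\Psi\in\overline{\mathbb Q}[t^{\pm1}]$ be independent of $x$.*

1. *The set $\{n:u_n=0\}$ is eventually periodic.*
2. *Let $u_k\ne0$, and let $d$ be the greatest common divisor of some positive integers $a$ with $w_a\ne0$. Then $u_n\ne0$ for all large $n\equiv k\pmod d$.*

*Proof.* We may assume that $u$ is not eventually zero, and take $M$ from Lemma 2.2. For each class $j$ modulo $M$ on which $u$ is not eventually zero, apply Theorem 3.1 to $(\Phi^M,\Phi^j\Psi)$ with $H=0$. Taking for $\xi$ a fixed root of unity outside $\Sigma$ bounds the zeros in that class. This proves (1).

For (2), let $M$ be a period divisible by $d$. If $u_{k'}w_a\ne0$, then Lemma 2.1 gives $u_{ap+k'}\ne0$ for every large prime $p\equiv1\pmod M$. Repeating this step produces arbitrarily large nonzero indices in every class modulo $M$ that is congruent to $k$ modulo $d$. ∎

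## 4. An upper bound for the height of the roots

We next use differentiation in $x$ to control the roots of large height. Identify two sequences in $K(x)$ when they agree for large $n$. Such sequences form a vector space over $K(z,x)$, with $z$ acting as $n$. Let $\sigma$ be the shift, let $\partial=d/dx$, and let $\mathcal M$ be the span of all $\sigma^l\partial^iu$ with $l,i\ge0$.

A *differential vector* is an element $G\in\mathcal M^e$, for some $e$, with the following properties for large $n$. The vector $G_n$ is polynomial, has degree and height $O(n)$, and satisfies
$$b(x)\,G_n'=B(n,x)\,G_n,\qquad0\ne b\in K[x],\quad B\in M_e(K(z)[x]). \tag{4.1}$$
Write $\nabla_n=\partial-B(n,x)/b$, and use the same symbol on exterior powers. In Sections 4–6, a subspace of $\overline{\mathbb Q}(x)^e$ is *stable* if $\nabla_n$ preserves it. Its Plücker vector then satisfies
$$b\,\nabla_ny=\varrho\,y, \tag{4.2}$$
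where $\varrho$ is a polynomial of bounded degree.

**Theorem 4.1 (Height bound).** *Let $G$ be a differential vector and $\ell\in K[z,x]^e$ a row. There are constants $H,C$ such that, for each large $n$, some stable subspace $W_n\ni G_n$ of degree at most $C$ satisfies, for all $\xi\in\overline{\mathbb Q}$,*
$$\ell(n,\xi)G_n(\xi)=0,\quad h(\xi)>H\qquad\Longrightarrow\qquad\ell(n,\xi)W_n(\xi)=0.$$

We first construct a convenient basis of $\mathcal M$, and then exclude stable subspaces of intermediate degree.

**Lemma 4.2.** *The space $\mathcal M$ has a finite basis that forms a differential vector.*

*Proof.* By Theorem 1.4(1), the series $x^i(T\partial_T)^j\partial^kU$ with $i+j+k\le N$ lie in a $K$-space of dimension $O(N^2)$. They are therefore dependent for large $N$. This gives a differential equation for $u$ over $K[z,x]$. Together with the recurrence for $u$, it shows that $\mathcal M$ has finite dimension. The injective semilinear map $\sigma$ is thus bijective.

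Let $\Lambda$ be the lattice spanned by any basis over the principal ideal domain $K(z)[x]$. Its localization is preserved by $\partial$ at all but finitely many primes. Call an exceptional prime *moving* if it has no generator in $K[x]$. No positive power of $\sigma$ fixes a moving prime. Hence, for large $j$, the lattice $\sigma^j\Lambda$ is preserved by $\partial$ at every moving prime of $\Lambda$.

Take the lattice that agrees with $\sigma^j\Lambda$ at those primes and with $\Lambda$ elsewhere. A basis $G$ of it satisfies (4.1). Each entry of $G_n$ is a combination of finitely many $\partial^iu_{n+l}$, with coefficients that are fixed rational functions of $n$ and $x$. Its poles thus have bounded order, and by (4.1) they lie among the roots of $b$. Multiplication by a fixed power of $b$ makes $G_n$ polynomial and preserves the form of (4.1). The degree is $O(n)$, and Gelfond's inequality gives $h(G_n)=O(n)$. ∎

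**Lemma 4.3.** *Let $G$ be a differential vector. There are $\varepsilon>0$ and $C$ such that, for large $n$, each stable $W\ni G_n$ with $\deg W\le\varepsilon n$ contains a stable $W'\ni G_n$ with $\deg W'\le C$.*

*Proof.* Suppose first that $G$ is the basis of Lemma 4.2. We use a form of Fuchs' relation to show that $W'=W$ works. Write $\sigma G=SG$ with $S\in\mathrm{GL}_e(K(z,x))$. Differentiation gives
$$\nabla_{z+1}\circ S=S\circ\nabla_z. \tag{4.3}$$

If the assertion fails, there are $n_j\to\infty$ and stable subspaces of a common dimension $d$ whose degrees satisfy $D_j\to\infty$ and $D_j/n_j\to0$. Let $y_j,\varrho_j$ be as in (4.2). Let $\Omega$ be a nonprincipal ultrapower of $\overline{\mathbb Q}$, which is an algebraically closed field. The sequences $n_j,D_j,\varrho_j$ define elements $\nu,D\in\Omega$ and $\varrho\in\Omega[x]$, with $\nu$ transcendental over $\overline{\mathbb Q}$.

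Let $\theta$ be a root of $b$ or the point $\infty$. Consider the formal Laurent series $\omega$ over $\Omega$ at $\theta$ for which $\nabla_\nu y=\omega y$ has a nonzero formal Laurent solution in the $d$th exterior power. Let $E_\theta\subset\Omega/\mathbb Z$ be the set of residues of the forms $\omega\,dx$. This set is finite by the Jordan–Hölder theorem, because the residue modulo $\mathbb Z$ is an invariant of a connection of rank one.

At a root of $b$, the Taylor coefficients of the $y_j$ give a nonzero solution with $\omega=\varrho/b$. At infinity, those of $x^{-D_j}y_j$ give one with $\omega=\varrho/b-D/x$. By the residue theorem, the class of $D$ lies in the finite set $E=\sum_\theta E_\theta$.

By (4.3), $E$ is preserved by every automorphism of $\Omega/\overline{\mathbb Q}$ that sends $\nu$ into $\nu+\mathbb Z$. It follows that $D$ is algebraic over $\overline{\mathbb Q}(\nu)$, since otherwise its orbit would contain $D+\overline{\mathbb Q}$. Also, some automorphism sends $\nu$ to $\nu+i$ and $D$ to $D+i'$, with integers $i\ge1$ and $i'$. It fixes $D-i'\nu/i$. The minimal polynomial of this element over $\overline{\mathbb Q}(\nu)$ is then invariant under $\nu\mapsto\nu+i$, so it has constant coefficients. Thus $D_j-i'n_j/i$ is constant for infinitely many $j$. This contradicts $D_j\to\infty$ and $D_j/n_j\to0$.

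In general, write $G=VG^0$, where $G^0$ is the basis just treated and $V$ is a matrix over $K(z,x)$. Then $V$ intertwines the two connections. The preimage of $W$ under $V(n,x)$ is stable, contains $G_n^0$, and has degree $O(\deg W+1)$. For small $\varepsilon$ its degree is therefore bounded. Take its image as $W'$. ∎

**Proof of Theorem 4.1.** We may assume that $G_n\ne0$. After an integer translation of $x$ we have $b(0)\neq0$, and hence $G_n(0)\ne0$. Let $\delta$ now bound the degrees in $x$ of $b,B,\ell$. For a small fixed $\eta>0$, put
$$I=\lfloor\eta n\rfloor,\qquad L=(2\delta+2)I,\qquad J=2eL.$$
By Theorem 1.7 there is a nonzero polynomial $q$, of degree at most $J$ and height $O(n)$, such that
$$qG_n=N_0+O(x^{J+L+1}),\qquad\deg N_0\le J.$$
For $0\le i\le I$ put $N_i=b^i\nabla_n^iN_0/i!$. This is a polynomial vector of degree at most $J+\delta i$. Since $\nabla_nG_n=0$,
$$b^i\,\frac{q^{(i)}}{i!}\,G_n=N_i+O(x^{J+L-I}). \tag{4.4}$$
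Thus $N_i$ is a truncation of the left side, and has height $O(n)$.

Let $d$ be maximal such that $N_0,\dots,N_{d-1}$ are independent over $\overline{\mathbb Q}(x)$. Their span $W$ is stable; let $y$ be its Plücker vector. The vector $N_0/q$ takes the value $G_n(0)$ at $0$, so $G_n\wedge y$ vanishes there. By (4.2), $G_n\wedge y$ solves a linear system regular at $0$. It therefore vanishes identically, and $G_n\in W$.

For small $\eta$ we have $\deg W\le e(J+\delta e)\le\varepsilon n$. Let $W_n\subset W$ be given by Lemma 4.3. Write $\ell$ for $\ell(n,x)$, and suppose that $(\ell G_n)(\xi)=0$ with $h(\xi)>H$. It suffices to prove $\ell(\xi)W(\xi)=0$ when $H$ is large.

Multiply (4.4) by $\ell$. We obtain a polynomial of degree and height $O(n)$ that vanishes at $\xi$ and has the form
$$F=\ell N_i+x^{N}F_1,\qquad N=J+L-I,\qquad\deg(\ell N_i)\le N-I.$$
We apply Lenstra's gap argument [13]. Up to a factor $\deg F+1$ at the infinite places,
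$$|(\ell N_i)(\xi)|_v\le\begin{cases}\|F\|_v\,|\xi|_v^{N}&\text{if }|\xi|_v\le1,\\ \|F\|_v\,|\xi|_v^{N-I}&\text{if }|\xi|_v>1.\end{cases}$$
If $(\ell N_i)(\xi)\ne0$, the product formula gives $I\,h(\xi)=O(n)$. For large $H$ we conclude that $(\ell N_i)(\xi)=0$ for all $i\le I$.

For large $H$ we also have $b(\xi)\ne0$. Let $\psi$ be the formal row solution of $\psi'=-\psi B(n,x)/b$ at $\xi$ with $\psi(\xi)=\ell(\xi)$. Then $(\psi N_0)^{(i)}=\psi\nabla_n^iN_0$ vanishes at $\xi$ for $i\le I$. Hence each $\psi N_i$ with $i<d$ vanishes there to order at least $I-e$.

Write $N_0\wedge\dots\wedge N_{d-1}=\chi y$ with $\chi$ a polynomial. Contraction with $\psi$ shows that $\chi\,\iota_\psi y$ vanishes at $\xi$ to order at least $I-e$. If $\ell(\xi)W(\xi)\ne0$, then $\iota_\psi y$ is nonzero at $\xi$, so $\chi$ itself vanishes to that order. A nonzero coordinate of $\chi y$ has degree and height $O(n)$. By (1.2), $(I-e)h(\xi)=O(n)$, which is false for large $H$. ∎

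## 5. Two local arguments for pencils

Exact irreducibility requires a large factor and the absence of roots of large height. Throughout this section, $\Psi=1$ and $\Phi=f+xg$, where $f,g\in K[t^{\pm1}]$ and $\operatorname{CT}(g^k)=1$ for all $k$. Thus $w_n$ is monic of degree $n$. We also assume that, for large $n$,
$$b(x)\,w_n^{(e)}=\sum_{i<e}b_i(n,x)\,w_n^{(i)},\qquad0\neq b\in K[x],\quad b_i\in K[z,x]. \tag{5.1}$$
Then $G_n=(w_n,w_n',\dots,w_n^{(e-1)})^{\mathsf T}$ is a differential vector, and its matrix $B$ is polynomial in both variables.

### 5.1 A large irreducible factor

**Proposition 5.1.** *Let $a\in\{1,2\}$, and suppose that $w_a$ is irreducible and coprime to $b$. Then $w_n$ has an irreducible factor of degree $n-o(n)$.*

*Proof.* By the prime number theorem, or Chebotarev's theorem if $a=2$, we can write $n=ap+k$ with $0\le k=o(n)$ and with $w_a$ irreducible modulo a prime $\mathfrak p$ of $K$ above $p$. Let $\alpha$ be a root of $w_a$. For large $n$, the field $E=K_{\mathfrak p}(\alpha)$ is unramified over $\mathbb Q_p$, all fixed coefficients are integral, and $b(\alpha)$ is a unit. Normalize $v_p(p)=1$.

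Write $w_n(\alpha+X)=\sum c_jX^j$, and let $N$ be the least index for which $c_N$ is a unit. By Lemma 2.1, $w_n\equiv w_a^pw_k$. Since $w_k$ is monic,
$$p\le N\le p+k<2p.$$
Therefore $w_n^{(N)}(\alpha)=N!\,c_N$ has valuation exactly $1$. Repeated differentiation of (5.1) expresses this number as an integral combination of $c_0,\dots,c_{e-1}$. So there is a least $i<e$ with $v_p(c_i)=1$.

As $N>2e$, the Newton polygon has an edge from $(i,1)$ to $(N,0)$. A corresponding root of $w_n$ generates an extension of $K_{\mathfrak p}$ with ramification index at least $N-i$. This root is congruent to $\alpha$, so the residue degree is at least $a$. Its degree over $K$ is therefore at least $a(p-e)=n-o(n)$. ∎

### 5.2 Exclusion of roots of large height

**Proposition 5.2.** *If $w_1$ is coprime to $b$, the roots of all the $w_n$ have bounded height.*

*Proof.* Apply Theorem 4.1 with $\ell=\pi$, and fix an integer $x_1$ with $b(x_1)\ne0$. Let $Z$ be the set of pairs $(z,v)\in\overline{\mathbb Q}\times\overline{\mathbb Q}^e$ with the following property. There exist $\xi\in\overline{\mathbb Q}$, a polynomial $\varrho$, and a vector $y$ in some exterior power, with coprime polynomial coordinates of degree at most $C$, such that
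$$b\,\nabla_zy=\varrho y,\qquad v\wedge y(x_1)=0,\qquad\iota_\pi y(\xi)=0. \tag{5.2}$$
If the proposition fails, then $(n,G_n(x_1))\in Z$ for infinitely many $n$. We first extend this to a whole progression, and then examine a special index in that progression.

The degree of $\varrho$ is bounded, so $Z$ is constructible by Chevalley's theorem. It is also invariant under scaling $v$. Membership is thus decided by the vanishing of finitely many polynomials $\Theta(z,v)$, homogeneous in $v$.

Each sequence $\Theta(n,G_n(x_1))$ has the form (1.1) in the index $n-e$. To see this, note that
$$w_n^{(i)}=n(n-1)\cdots(n-i+1)\operatorname{CT}(g^i\Phi^{n-i}).$$
Products of a fixed number of these constant terms are obtained by using copies of $\Phi$ in disjoint variables. Polynomial factors are obtained from $\binom Nj=\operatorname{CT}((1+t_0)^Nt_0^{-j})$.

By Corollary 3.5(1), $(n,G_n(x_1))\in Z$ for all large $n$ in some class modulo an integer $M$. By Corollary 3.5(2), applied at each root of $b$, this class contains a positive integer $a$ with $w_a$ coprime to $b$.

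Take $n=ap$ with $p\equiv1\pmod M$ a large prime, and choose $\xi,\varrho,y$ as in (5.2). Uniqueness of solutions at $x_1$ gives $G_n\wedge y=0$. Contracting with $\pi$ at $\xi$ gives $w_n(\xi)y(\xi)=0$, so $w_n(\xi)=0$.

Reduce at a place above $p$, after scaling $y$ to have Gauss norm $1$. The polynomial $\varrho$ is then integral, and so is $\xi$. Lemma 2.1 gives
$$\overline G_n=(\overline w_a^{\,p},0,\dots,0)^{\mathsf T}.$$
Hence $\overline w_a(\overline\xi)=0$, and so $\overline b(\overline\xi)\ne0$.

The identity $\overline G_n\wedge\overline y=0$ shows that the coordinates of $\overline y$ not involving the first basis vector vanish. The last condition in (5.2) shows that the other coordinates vanish at $\overline\xi$. So $\overline y$ vanishes at $\overline\xi$ to some order $\mu$ with $1\le\mu\le C<p$. Then $\overline b\,\overline y'$ has order $\mu-1$ there, whereas the first equation in (5.2) forces order at least $\mu$. This is a contradiction. ∎

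## 6. Comparison of the bounds and proofs of the main theorems

We first combine the degree and height bounds for arbitrary $\Phi,\Psi$. We then verify the hypotheses of Section 5 for the two classes of pencils.

**Proof of Theorem 1.1.** We may assume that $u$ is not eventually zero, and we may ignore finitely many $n$. Let $G$ be the basis of Lemma 4.2. Choose a polynomial $\gamma(z,x)\ne0$ and a polynomial row $\ell$ with $\gamma u=\ell G$, and apply Theorem 4.1.

If $u_n\ne0$, then $\ell(n,x)$ does not annihilate $W_n$. So some polynomial vector $v\in W_n$ of bounded degree satisfies $\ell(n,x)v\ne0$. Every root of $u_n$ of height greater than $H$ is a root of this polynomial. There are thus only boundedly many such roots.

For the other roots, take $M$ from Lemma 2.2. Apply Theorem 3.1 to $(\Phi^M,\Phi^j\Psi)$ for each class $j$ modulo $M$ on which $u$ is not eventually zero. Outside a fixed finite set, these roots have degree at least a constant times $n$. The last assertion follows from $\deg u_n=O(n)$. ∎

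**Lemma 6.1.** *In the setting of Section 5, suppose that the roots of the $w_n$ have bounded height and that $w_n$ has an irreducible factor of degree $n-o(n)$. Then, for large $n$, $w_n$ is a power of $w_1$ times an irreducible polynomial.*

*Proof.* The complementary factor has degree $o(n)$. By Theorem 3.1, its roots lie in a fixed finite set $\Sigma$. If $\xi\in\Sigma$ and $w_1(\xi)\ne0$, then Corollary 3.5(2) gives $w_n(\xi)\ne0$ for large $n$. ∎

**Proof of Theorem 1.2.** Rescale $x$ so that $\operatorname{CT}g=1$. The origin is a vertex of the polytope of $g$, so $\operatorname{CT}(g^k)=1$ for all $k$. Also $w_1=x$. By Propositions 5.1 and 5.2 and Lemma 6.1, it suffices to establish (5.1) with $b(0)\ne0$.

We use Griffiths–Dwork reduction. With the notation of Theorem 1.8, put $\vartheta_j=t_j\,\partial/\partial t_j$ and, for $R\in S_i$,
$$[R]_i=n(n-1)\cdots(n-i+1)\operatorname{CT}(R\,\Phi^{n-i}).$$
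Extend this symbol linearly over $K(x)$. For $R\in S_i$ we have
$$\partial[R]_i=[gR]_{i+1},\qquad[R\Phi]_{i+1}=(n-i)[R]_i,\qquad[R\,\vartheta_j\Phi]_{i+1}=-[\vartheta_jR]_i.$$

Fix a large $i_0$. By Theorem 1.8, the map
$$(R_0,\dots,R_m)\longmapsto R_0\Phi+\sum_jR_j\vartheta_j\Phi$$
from $S_{i_0}^{m+1}$ to $S_{i_0+1}$ is surjective at $x=0$. It is therefore surjective over a ring $\mathcal O=K[x,1/b_*]$ with $b_*(0)\ne0$.

The three identities show that the $\mathcal O[z]$-module generated by the $[R]_i$ with $i\le i_0$ is preserved by $\partial$. This module is Noetherian and contains $w=[1]_0$. Hence some $w^{(e)}$ is an $\mathcal O[z]$-combination of the preceding derivatives. This is (5.1), with $b$ a power of $b_*$. ∎

**Proof of Theorem 1.3.** Put $e=r+s$ and
$$g=\prod_{i=1}^{e-1}(1+t_i),\qquad f=g\prod_{i=1}^{r-1}t_i^{-1}\prod_{i=r}^{e-1}(1+t_i^{-1}).$$
The binomial theorem gives $w_n(x)=x^n\mathcal A_n^{r,s}(1/x)$, so it suffices to factor $w_n$. With $\vartheta=x\partial$, comparison of consecutive coefficients gives
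$$x(n-\vartheta)^ew_n=\vartheta^r(2n+1-\vartheta)^sw_n.$$
This has the form (5.1) with $b=x^e(x-(-1)^r)$.

If $s\ge1$, then $w_1=x+2^s$ is coprime to $b$. Propositions 5.1 and 5.2 then give the hypotheses of Lemma 6.1.

Suppose that $s=0$, so that $e=r\ge2$. Then $w_2=x^2+2^rx+1$ is irreducible and coprime to $b$, and Proposition 5.1 applies. To bound the heights, it suffices to show that the subspace $W_n$ of Theorem 4.1 is the whole space for large $n$. Otherwise its annihilator gives a relation
$$\sum_{l=0}^{l_0}x^lc_l(\vartheta)\,w_n=0,\qquad c_0\ne0,\quad\deg c_l<r,$$
with $l_0$ bounded. Extracting the coefficient of $x^k$ gives
$$\sum_{l=0}^{l_0}c_l(k-l)\prod_{j=0}^{l-1}\Bigl(\frac{k-j}{n-k+j+1}\Bigr)^r=0\qquad(0\le k\le n).$$
The left side is a rational function of $k$ of bounded degree, so it vanishes identically for large $n$. Every term with $l\ge1$ vanishes to order at least $r$ at $k=0$. This forces $c_0=0$, a contradiction.

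In all cases, therefore, Lemma 6.1 shows that $w_n$ is a power of $x+2^s$ times an irreducible polynomial. It remains to find the exponent. At $\xi=-2^s$,
$$w_2(\xi)=4^s-(2^r-1)6^s\ne0,\qquad w_3(\xi)=4^s\bigl(5^s-2^s-3^r(5^s-4^s)\bigr).$$
For $s\ge1$ we have $5^s-2^s\le3(5^s-4^s)$, with equality only when $s=1$. Hence $w_3(\xi)=0$ exactly when $s=0$ or $r=s=1$. Outside these cases, Corollary 3.5(2) gives $w_n(\xi)\ne0$ for all large $n$.

In the two exceptional cases, the same corollary gives $w_n(\xi)\neq0$ for large even $n$. For odd $n$ we have $w_n(\xi)=0$, because $\mathcal A_n^{r,0}$ is palindromic and $\mathcal A_n^{1,1}(x)=P_n(1+2x)$. Finally, $w_n'=n\operatorname{CT}(\Phi^{n-1}g)$ and $\operatorname{CT}g=1$. Corollary 3.5(2), with $\Psi=g$, $k=0$ and $d=2$, shows that $w_n'(\xi)\ne0$ for large odd $n$. The root is therefore simple, which completes the proof. ∎
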